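\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hi}{\mathcal H_\infty}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Commutative Geometries are Manifolds:\\ Either Regularity or Orientability Suffices}
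\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Connes' reconstruction theorem recovers a closed oriented manifold from a commutative spectral triple obeying five axioms, two of them in a strengthened form. We show that three of the original axioms, namely first order, finiteness and regularity, already give a closed manifold, which need not be orientable. We also show that regularity may be dropped altogether if the other four original axioms are kept. Regularity and orientability may be dropped together in dimension one, and in no higher integer dimension.
\end{abstract}

\section{Introduction}

A commutative spectral triple $(\A,\HH,\D)$ consists of a commutative $*$-algebra $\A$ of operators on a Hilbert space $\HH$ and a self-adjoint operator $\D$. The model is the algebra of smooth functions on a closed spin manifold, with the Dirac operator. Connes \cite{C96} proposed axioms which should single out this model. Five of them are meant to produce the manifold: dimension, first order, regularity, orientability, and finiteness with absolute continuity. The others concern the spin structure.

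Rennie \cite{R} formulated the reconstruction theorem in detail and proposed a proof, and a second proof was proposed by Rennie and V\'arilly \cite{RV1}. Both turned out to be incomplete; see the introductions of \cite{RV1} and \cite{C13}. The theorem was established by Connes \cite{C13} in the following form. Suppose that the five axioms hold, that the Hochschild cycle giving the orientation is antisymmetric, and that one of two further conditions holds: every $\A$-linear endomorphism of the smooth domain of $\D$ is regular, or $\A''$ acts with the multiplicity of a spinor bundle. Then $\A=C^\infty(X)$ for a closed oriented manifold $X$. \'Ca\'ci\'c \cite{Ca} relaxed the relation between the cycle and $\D$, and Lord, Rennie and V\'arilly \cite{LRV} gave a version for oriented Riemannian manifolds. Both deduce their results from Connes' theorem.

In all of this work the coordinates come from the Hochschild cycle and the analysis rests on regularity. Orientability has also been identified as the axiom which excludes orbifolds \cite{RV2}. We prove that each of these two axioms is unnecessary in the presence of the other.
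\begin{itemize}
\item First order, finiteness and regularity imply that $\A=C^\infty(X)$ for a closed manifold $X$ and that $\D$ is elliptic. No Hochschild cycle, summability hypothesis, Dixmier trace or strengthening of regularity is needed. Every closed manifold arises in this way.
\item The four axioms other than regularity imply the same, with $X$ oriented. The cycle need not be antisymmetric.
\item The three axioms other than regularity and orientability imply the same in dimension $p=1$. For every integer $p\geq2$ they admit a solution which is not even a topological manifold.
\end{itemize}
In particular the five axioms suffice exactly as they were stated in \cite{C96}. We show in addition that first order and finiteness alone always give a manifold on a dense open subset of the spectrum.

Here is a sketch of the argument. The matrix entries of $f\mapsto[\D,f]$ are derivations of $\A$. They generate a Lie algebra of vector fields, and so a tangent space $T_x$ at each point $x$ of the spectrum. Integration by parts bounds $\dim T_x$ by the degree of summability of $\D$, which is automatically finite. Where $\dim T_x$ is locally constant, we obtain flows for the generating vector fields by repeatedly compressing the wave group $e^{it\D}$ to a line bundle. The flows sweep out a leaf through $x$. This leaf is a neighbourhood of $x$, because it carries a smooth section which does not vanish at $x$. Orientability enters only to make $\dim T_x$ constant.

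Without an orientation, $\dim T_x$ might jump, and the regular case needs a different method. We choose functions $a=(a_1,\dots,a_d)$ which ought to be coordinates at $x$, and subtract from $\D$ its part transverse to the fibres of $a$. A virial identity shows that the remainder is elliptic along the fibre through $x$. On the other hand its symbol vanishes at $x$, and these facts are compatible only if $x$ is isolated in that fibre. The transverse operators then carry this information to the neighbouring fibres. Neither argument uses Voiculescu's theorem on quasicentral approximate units, and neither assumes the reconstruction theorem.

Section 2 collects standard results, and Section 3 gives the axioms. The main theorem is stated and proved in Section 4. Section 5 contains the counterexample.

\section{Background}

\subsection{Operators}\label{ops}

Let $\D$ be a self-adjoint operator on $\HH$. Put $\Lambda=1+|\D|$ and $\Hi=\bigcap_m\Dom\D^m$. This is a Fr\'echet space for the norms $\|u\|_s=\|\Lambda^su\|$, $s\in\Z$. We write $\HH_s$ for its completion in $\|\cdot\|_s$. The inner product, which is linear in the second variable, puts $\HH_s$ and $\HH_{-s}$ in duality. Let $\Pi_r$ be the spectral projection of $\D$ for $[-r,r]$ and let $N(r)=\Tr\Pi_r$. If $N(r)$ is always finite, the inclusions $\HH_{s+1}\subset\HH_s$ are compact. Bounded subsets of $\Hi$ are then relatively compact, and the Arzel\`a--Ascoli theorem applies to bounded equicontinuous families of curves in $\Hi$.

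An operator on $\Hi$ has \emph{order $m$} if it is bounded from $\HH_{s+m}$ to $\HH_s$ for every $s\in\Z$. Let $\delta(T)=[|\D|,T]$, and call a bounded operator \emph{regular} if it lies in $\bigcap_k\Dom\delta^k$. The regular operators form a $*$-algebra which is stable under $\delta$ and under smooth functions of self-adjoint elements. They preserve $\Hi$ and have order $0$. For regular $T$ and $m\in\Z$,
\begin{equation}\label{calc}
[\Lambda^m,T]-m\,\delta(T)\Lambda^{m-1}\quad\text{has order }m-2 .
\end{equation}
These facts follow from $\Lambda^mT=\sum_k\binom mk\delta^k(T)\Lambda^{m-k}$ for $m\geq0$, and from $\|\delta^k(e^{itT})\|=O(|t|^k)$ for $T=T^*$; see \cite{CM} and \cite[\S2]{C13}.

We also use the Riesz--Schauder theorem. An operator $K$ on a Hilbert space is compact if and only if $K^*$ is, and then $\ker(K-\bar\kappa)$ and $\ker(K^*-\kappa)$ have the same finite dimension for each $\kappa\neq0$.

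\subsection{Measure}

Fix a Dixmier trace $\Tr_\omega$, \cite[IV.2]{C94}. On a positive operator with eigenvalues $\mu_1\geq\mu_2\geq\cdots$ and $\mu_n=O(1/n)$, it is a generalised limit $\lim_\omega(\log M)^{-1}\sum_{n\leq M}\mu_n$. We need it only through the following well known comparison.

\begin{lemma}\label{dix}
Suppose that $N(r)=O(r^p)$ with $p>0$, and let $f\geq0$ be a bounded operator. Then $\Tr_\omega(f\Lambda^{-p})$ lies between the lower and upper limits of $r^{-p}\Tr(f\Pi_r)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Take an orthonormal basis with $\Lambda u_n=\ell_nu_n$ and $\ell_n$ increasing. Ky Fan's inequality for $\Lambda^{-p/2}f\Lambda^{-p/2}$ gives
\[
\Tr_\omega(f\Lambda^{-p})\geq\lim\nolimits_\omega\frac1{\log M}\sum_{n\leq M}\ell_n^{-p}\langle u_n,fu_n\rangle .
\]
Both sides are linear in $f$ and they agree for $f=1$. Applying the inequality to $\|f\|-f$ shows that it is an equality. Since $\ell_n^p\geq cn$, the sum changes by $O(1)$ if it is taken over $\ell_n^p\leq M$ instead. By partial summation it then equals $p\int_1^{M^{1/p}}r^{-p-1}\Tr(f\Pi_{r-1})\,dr+O(1)$.
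\end{proof}

Now let $\D$ be a symmetric first order differential operator on a $p$-manifold $M$, with Hermitian principal symbol $\sigma$. In local coordinates put
\begin{equation}\label{Theta}
\Theta(y)=(2\pi)^{-p}\int_{\R^p}\#\{\text{eigenvalues of }\sigma(y,\zeta)\text{ in }(-1,1)\}\,d\zeta\ \in[0,\infty].
\end{equation}
If $M$ is closed and $\D$ is elliptic, the local Weyl law states that
\begin{equation}\label{weyl}
\lim_{r\to\infty}r^{-p}\Tr\big(f\phi(\D/r)\big)=(2\pi)^{-p}\int_{T^*M}f\,\tr\phi(\sigma).
\end{equation}
Here $f$ is smooth, and $\phi$ is an even Schwartz function or the indicator function of $[-1,1]$. In the latter case the right side is $\int f\Theta\,dy$. This follows from the leading term of the heat expansion of $\D^2$, \cite{Gi}, and Karamata's theorem.

\subsection{Geometry}\label{geom}

We use local uniqueness for symmetric hyperbolic systems, \cite{F}. Let $H_0,\dots,H_d$ be smooth matrix functions on a closed ball $B\subset\R^d$ centred at $0$, with $H_1,\dots,H_d$ Hermitian. There is $\eps>0$ such that every $C^1$ solution $v(\tau,t)$ of $\p_\tau v=\sum_{j\geq1}H_j\p_{t_j}v+H_0v$ on $\R\times B$ with $v(0,\cdot)=0$ satisfies $v(\tau,0)=0$ for $|\tau|\leq\eps$.

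The irreducible complex Clifford modules of a $p$-dimensional Euclidean space have dimension $2^{[p/2]}$. On an oriented Riemannian manifold, a Hermitian bundle of such modules is the spinor bundle of a spin$^c$ structure. It comes from a spin structure if it carries a charge conjugation. This is an antiunitary bundle map $J$ with $J^2=\pm1$ which commutes or anticommutes with Clifford multiplication by real covectors and with the grading, the signs being the usual ones for $p$ mod $8$. See \cite{Pl} and \cite[Chapter 9]{GVF}.

\section{Definitions and Axioms}

From now on $\A$ is a commutative $*$-algebra of bounded operators on $\HH\neq0$ containing the identity, and $\D$ is self-adjoint. We write the norm closure of $\A$ as $C(X)$.

\begin{definition}
The triple $(\A,\HH,\D)$ is a \emph{weak geometry} if it satisfies the following two axioms.

\smallskip\noindent
i) \underline{Finiteness.} We have $\A\Hi\subset\Hi$. There are a projection $e=e^*=e^2\in M_n(\A)$, an isomorphism of $\A$-modules $\Hi\cong e\A^n$, and a finite positive Radon measure $\lambda$ on $X$, such that
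\[
\langle u,v\rangle=\int_X(u,v)\,d\lambda\quad\text{for }u,v\in\Hi,\qquad\text{where }(u,v)=\sum_iu_i^*v_i\in\A .
\]
ii) \underline{First order.} $[[\D,a],b]=0$ on $\Hi$ for all $a,b\in\A$.
\end{definition}

We identify $\Hi$ with $e\A^n$, write $e_1,\dots,e_n$ for the columns of $e$, and put $|u|^2=(u,u)$. Let $E$ be the vector bundle with fibres $E_x=e(x)\C^n$. By ii), each $[\D,a]$ lies in $\End_\A\Hi=eM_n(\A)e$ and is therefore bounded. We shall see that $\D$ has compact resolvent, so a weak geometry is a spectral triple.

\begin{definition}
A weak geometry may satisfy the following further axioms, in which $p>0$.

\smallskip\noindent
iii) \underline{Regularity.} The operators $a$ and $[\D,a]$ are regular for all $a\in\A$.

\smallskip\noindent
iv) \underline{Dimension $p$.} $N(r)=O(r^p)$.

\smallskip\noindent
v) \underline{Absolute continuity in dimension $p$.} Axiom iv) holds, and the data in i) are such that $\int f\,d\lambda=\Tr_\omega(f\Lambda^{-p})$.

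\smallskip\noindent
vi) \underline{Orientability in dimension $p$.} The number $p$ is an integer, and there is a Hochschild cycle $c=\sum a_0\otimes\cdots\otimes a_p\in Z_p(\A,\A)$ for which $\pi(c)=\sum a_0[\D,a_1]\cdots[\D,a_p]$ is self-adjoint and invertible.
\end{definition}

The five axioms of \cite{C96}, as set out in \cite[\S2]{C13}, imply all of i)--vi). There i) and v) form a single axiom, and $\pi(c)$ is required to be $1$ or a grading. Replacing $|\D|^{-p}$ by $\Lambda^{-p}$ does not change the Dixmier trace.

For $\xi\in\Hi$ consider, as in \cite{C13}, the $*$-derivation
\[
Y_\xi f=i(\xi,[\D,f]\xi),\qquad f\in\A .
\]
By polarisation, the matrix entries of $f\mapsto[\D,f]$ are linear combinations of the $Y_\xi$. Let $\g$ be the set of finite sums of derivations $bY$, where $b\in\A$ is real and $Y$ is one of the $Y_\xi$ or an iterated bracket of them. This is a real Lie algebra.

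\begin{definition}
The \emph{tangent space} $T_x$ at $x\in X$ is the real vector space of functionals $f\mapsto Yf(x)$ with $Y\in\g$. We write $X_0$ for the set of points near which $\dim T_x$ is constant.
\end{definition}

\begin{definition}
A weak geometry is \emph{classical} if $X$ is a closed smooth manifold, $\A=C^\infty(X)$, $\lambda$ is a smooth positive density, and $\D$ is a first order differential operator on $\Hi=C^\infty(X,E)$. Different components of $X$ may have different dimensions.
\end{definition}

\section{Statement and Proof of the Theorem}

\subsection{Statement}

\begin{theorem}\label{main}
Let $(\A,\HH,\D)$ be a weak geometry.
\begin{enumerate}
\item[1)] The dimension axiom holds for some $p$, and $\dim T_x\leq p$ for every such $p$. The set $X_0$ is open and dense in $X$. It is a smooth manifold with tangent spaces $T_x$, and $C_c^\infty(X_0)\subset\A|_{X_0}\subset C^\infty(X_0)$. If $X_0=X$, the geometry is classical.
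\item[2)] If the dimension and orientability axioms hold for the same $p$, then the geometry is classical and $X$ is an oriented $p$-manifold.
\item[3)] If the geometry is regular, then it is classical and $\D$ is elliptic. Each $E_x$ is an orthogonal sum of Clifford modules for Euclidean metrics on $T_x^*X$, with $df$ acting by $[\D,f](x)$.
\item[4)] Suppose that the geometry is absolutely continuous in dimension $p$. If it is regular, or if it is orientable in dimension $p$, or if $p=1$, then it is classical, $X$ has dimension $p$ and $\D$ is elliptic.
\item[5)] Suppose that the geometry is regular and absolutely continuous in dimension $p$, and that $E$ has rank $2^{[p/2]}$. Put $\Gamma=1$ if $p$ is odd. If $p$ is even, suppose that there is a self-adjoint unitary $\Gamma$ commuting with $\A$ and anticommuting with $\D$. Then $X$ is a Riemannian spin$^c$ manifold with spinor bundle $E$, and $\D$ is a Dirac operator plus a self-adjoint endomorphism. Moreover $\Gamma=\pi(c)$ for a Hochschild $p$-cycle $c$. If the triple has a real structure $J$ in dimension $p$ with $JaJ^{-1}=a^*$, then $E$ comes from a spin structure.
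\end{enumerate}
\end{theorem}

\noindent\emph{Remark.} The operator $d+d^*$ on any closed Riemannian manifold gives a regular weak geometry. So by 3), a commutative unital $*$-algebra is the algebra of smooth functions on a closed manifold if and only if it has a faithful representation satisfying axioms i)--iii). Part 5) gives the spin manifold of \cite{C96,R} with orientability as a conclusion. As in \cite{C13}, the condition on the rank takes the place of Poincar\'e duality.

\subsection{Generalities}

The first lemma is known for regular triples, \cite{RV1,C13}. We check that it holds for all weak geometries.

\begin{lemma}\label{basic}
\emph{(a)} The measure $\lambda$ has full support, every $E_x$ is nonzero, and $\HH=L^2(X,E,\lambda)$.

\emph{(b)} With the norms $\sum_i\|fe_i\|_s$, the algebra $\A$ is a Fr\'echet space. The algebra and module operations and the inclusions $\A\subset C(X)$ and $\Hi\subset\A^n$ are continuous. So is every operator on $\A$ or $\Hi$ which has a formal adjoint with respect to $\lambda$.

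\emph{(c)} There is $s_0>0$ with $\sup|u|\leq C\|u\|_{s_0}$ on $\Hi$, and $N(r)=O(r^{2s_0})$. Bounded subsets of $\A$ are relatively compact.

\emph{(d)} If $a=(a_1,\dots,a_d)$ are real elements of $\A$, then $h\mapsto h(a)$ maps $C^\infty(\R^d)$ continuously into $\A$.
\end{lemma}

\begin{proof}
(a) holds because $\Hi$ is dense in $\HH$ and $C(X)$ acts faithfully.

(b) The function $\tr e$ takes values in $\{1,\dots,n\}$, so its inverse is a polynomial in $\tr e$. Suppose that $f_\nu e_i\to u_i$ in $\Hi$ for each $i$. Then $f_\nu$ converges in $L^2(\lambda)$ to $f=(\tr e)^{-1}\sum_i(e_i,u_i)\in\A$, and $u_i=fe_i$. So $\A$ is a closed subspace of $\Hi^n$, and it embeds continuously in $L^2(\lambda)$. Each map in the statement is, in each variable, closable for the $L^2$ norms. Continuity follows from the closed graph and Banach--Steinhaus theorems.

(c) The inequality follows from (b). If $u_1,\dots,u_M$ are orthonormal in the range of $\Pi_r$, it gives $\sum_i|u_i(x)|^2\leq C(1+r)^{2s_0}$ for every $x$, by Bessel's inequality. Integrating over $X$ bounds $M$.

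(d) For a polynomial $h$ the first order condition gives $[\D,h(a)]=\sum_j\p_jh(a)[\D,a_j]$. By induction,
\[
\D^m\big(h(a)e_i\big)=\sum_{|\alpha|\leq m}\p^\alpha h(a)\,u_{m,\alpha,i},
\]
with vectors $u_{m,\alpha,i}\in\Hi$ independent of $h$. Now approximate $h$ by polynomials in the $C^\infty$ topology.
\end{proof}

By (d) and the density of $\A$ in $C(X)$, for each compact subset $F$ of an open set $W$ there is a \emph{cutoff} $\chi\in\A$, with $0\leq\chi\leq1$, equal to $1$ near $F$ and supported in $W$. An element of $\A$ can be inverted near any compact set on which it does not vanish. Derivations of $\A$ are local, and continuous derivations obey the chain rule.

Call an operator $A$ on $\Hi$ \emph{differential} if $[[A,a],b]=0$ for all $a,b\in\A$. Then $[A,a]\in eM_n(\A)e$, and for $u=\sum_iu_ie_i$ we have
\begin{equation}\label{leib}
Au=\sum_i\big([A,u_i]e_i+u_i\,Ae_i\big).
\end{equation}
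In particular $A$ does not increase supports. The usual exponential weight argument gives finite propagation speed.

\begin{lemma}\label{prop}
Let $A$ be symmetric and differential, let $u(t)$ be a $C^1$ curve in $\Hi$ with $u'=iAu$, and let $f\in\A$ be real. If $u(0)$ is supported in $\{f\leq0\}$, then $u(t)$ is supported in $\{f\leq|t|\,\|[A,f]\|\}$.
\end{lemma}

\begin{proof}
For $\kappa>0$ the derivative of $\|e^{\kappa f}u\|^2$ is $-2i\kappa\langle e^{\kappa f}u,[A,f]e^{\kappa f}u\rangle$. Hence $\|e^{\kappa f}u(t)\|\leq e^{\kappa|t|\|[A,f]\|}\|u(0)\|$. Let $\kappa\to\infty$.
\end{proof}

Every $Y\in\g$ has a divergence, that is, an element $\dv Y\in\A$ such that
\begin{equation}\label{div}
\int Yf\,d\lambda=-\int f\dv Y\,d\lambda\qquad\text{for all }f\in\A.
\end{equation}
Indeed, the symmetry of $\D$ gives $\dv Y_\xi=i(\xi,\D\xi)-i(\D\xi,\xi)$, and the property passes to brackets and to multiples by elements of $\A$. So $Y$ has a formal adjoint and is continuous.

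A \emph{$d$-patch} consists of an open set $W\subset X$, real elements $a=(a_1,\dots,a_d)$ of $\A$, and $\p_1,\dots,\p_d\in\g$ with $\p_ja_k=\delta_{jk}$ on $W$. We allow $d=0$, in which case $\R^d$ is a point. If $a_1,\dots,a_d$ define linearly independent functionals on $T_x$, they belong to a patch around $x$. To see this, choose $Y_j\in\g$ with $Y_ja_k(x)=\delta_{jk}$ and invert the matrix $(Y_ja_k)$ near $x$. It follows that $\dim T_x$ is lower semicontinuous.

The first assertion below is Malliavin's integration by parts lemma \cite{Ma} in our setting.

\begin{lemma}\label{slice}
Let $(W,a,\p)$ be a nonempty $d$-patch. For $f\in\A$ supported in $W$, the measure $a_*(f\lambda)$ has a density $I_f\in C_c^\infty(\R^d)$. For each $t\in\R^d$ there is a positive Radon measure $\lambda_t$ on $W$, supported in $\{a=t\}$, with $I_f(t)=\int f\,d\lambda_t$. Moreover $N(r)\geq cr^d$ for large $r$, with $c>0$.
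\end{lemma}

\begin{proof}
By (\ref{div}),
\[
i\zeta_j\int e^{-i\zeta\cdot a}f\,d\lambda=\int e^{-i\zeta\cdot a}(\p_jf+f\dv\p_j)\,d\lambda .
\]
Iterating, we see that the Fourier transform of $a_*(f\lambda)$ decays rapidly. The functional $f\mapsto I_f(t)$ is positive, so it is a Radon measure. It is supported in $\{a=t\}$ because $I_{h(a)f}=hI_f$.

Take $0\neq\xi\in\Hi$ supported in $W$, and an open cube on which $I_{|\xi|^2}\geq c>0$. For $h$ smooth and supported in this cube,
\[
\|h(a)\xi\|^2\geq c\|h\|_{L^2}^2,\qquad
\|\D h(a)\xi\|=\Big\|h(a)\D\xi+\sum_j\p_jh(a)[\D,a_j]\xi\Big\|\leq C\|h\|_{H^1}.
\]
Disjoint translates of a bump function of width $1/r$ therefore give a subspace of $\Hi$, of dimension at least $c'r^d$, on which $\|\D u\|\leq C'r\|u\|$. Apply the min-max principle.
\end{proof}

Lemmas \ref{basic}(c) and \ref{slice} prove the first sentence of 1). The function $\dim T_x$ is bounded, integer valued and lower semicontinuous. In any nonempty open set it attains its maximum on an open subset, so $X_0$ is open and dense.

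Call $x$ a \emph{smooth point} if it lies in a patch $(W,a,\p)$ such that $a$ maps $W$ homeomorphically onto an open subset of $\R^d$, and every $f\in\A$ is a smooth function of $a$ on $W$. These charts are smoothly compatible, and $C_c^\infty(W)\subset\A$ by Lemma \ref{basic}(d). By the chain rule the $\p_j$ are the coordinate vector fields and they span $T_y$ for $y\in W$. By Lemma \ref{slice}, $\lambda$ has a smooth density $\rho$ in the chart, and (\ref{div}) gives $\p_j\rho=\rho\dv\p_j$. So the zero set of $\rho$ is open, and it is empty because $\lambda$ has full support.

If every point is smooth, a partition of unity gives $\A=C^\infty(X)$, and by (\ref{leib}) the geometry is classical. Our task is therefore to show that points are smooth.

\subsection{Proof of 1) and 2)}

\subsubsection{Leaves are open}

Let $(W,a,\p)$ be a $d$-patch. Put $c_j=[\D,a_j]$, and let $c_0$ be the matrix with columns $\D e_i$. At a point $y\in W$ with $\dim T_y=d$, the $\p_j$ form a basis of $T_y$. So $[\D,f]=\sum_j(\p_jf)c_j$ at $y$, and (\ref{leib}) becomes
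\begin{equation}\label{local}
\D u=\sum_{j=1}^dc_j\,\p_ju+c_0u\qquad\text{at }y.
\end{equation}
Here $\p_j$ acts on each component of $u\in\A^n$, and $c_1,\dots,c_d$ are skew-Hermitian.

\begin{lemma}\label{open}
Let $B\subset\R^d$ be an open ball about $0$. Let $\psi:B\to W$ be continuous, with $a\circ\psi=\mathrm{id}$ and $\dim T_{\psi(t)}=d$ for all $t$. Suppose that $\p(f\circ\psi)/\p t_j=(\p_jf)\circ\psi$ for all $f\in\A$ and all $j$. Then $\psi(B)$ is a neighbourhood of $x=\psi(0)$, and $x$ is a smooth point.
\end{lemma}

\begin{proof}
Each $f\circ\psi$ is smooth. Let $B'\subset B$ be a closed ball about $0$. For $u\in\Hi$, equation (\ref{local}) shows that $v(\tau,t)=(e^{i\tau\D}u)(\psi(t))$ solves a symmetric hyperbolic system with coefficients $ic_j\circ\psi$. So there is $\eps>0$ such that
\begin{equation}\label{dep}
u=0\text{ on }\psi(B')\quad\Longrightarrow\quad(e^{i\tau\D}u)(x)=0\text{ for }|\tau|\leq\eps .
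\end{equation}
Let $u_0,u_1,\dots$ be an orthonormal basis with $\D u_l=\mu_lu_l$. Its span is dense in $\Hi$, so we may number it so that $u_0(x)\neq0$. Choose a Schwartz function $\phi\geq0$ with $\phi(\mu_0)>0$ whose Fourier transform is supported in $[-\eps,\eps]$. By Lemma \ref{basic}(c), the series
\[
k=\sum_l\phi(\mu_l)\,\big(u_l(x),u_0(x)\big)\,u_l
\]
converges in $\Hi$, and $\langle k,u\rangle=\big(u_0(x),(\phi(\D)u)(x)\big)$. By (\ref{dep}), $\langle k,\chi k\rangle=0$ for every cutoff $\chi$ supported away from $\psi(B')$. Thus $k$ vanishes outside $\psi(B')$. On the other hand
\[
\big(u_0(x),k(x)\big)=\sum_l\phi(\mu_l)\,\big|\big(u_l(x),u_0(x)\big)\big|^2>0 .
\]
So $\{k\neq0\}$ is an open neighbourhood of $x$ contained in $\psi(B')$. On it, $a$ is a chart with inverse $\psi$.
\end{proof}

\subsubsection{The vector fields have flows}

Let $x\in X_0$. Choose a $d$-patch $(W,a,\p)$ around $x$ with $a(x)=0$ and $\dim T_y=d$ throughout $W$. Call a derivation $Z$ of $\A$ \emph{tangent} if $Zf=\sum_j(Za_j)\p_jf$ on $W$ for all $f$. Equivalently, $Zf(y)=0$ whenever $y\in W$ and all the $\p_jf(y)$ vanish. Every element of $\g$ is tangent. In particular $[\p_j,\p_k]=0$ on $W$.

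Connes \cite{C13} exponentiates the $Y_\xi$ using the strong form of regularity. We use instead a product formula of Chernoff's type \cite{Ch}, modelled on the quantum Zeno effect \cite{MS}.

\begin{lemma}\label{flow}
Let $\xi\in\Hi$ be supported in $W$, with $|\xi|\leq1/2$. There is a one-parameter group $\alpha_t$ of continuous $*$-automorphisms of $\A$ with $\frac d{dt}\alpha_tf=Y_\xi\alpha_tf=\alpha_tY_\xi f$. It is induced by homeomorphisms of $X$ which fix every point outside $W$.
\end{lemma}

\begin{proof}
Let $F\subset W$ be a compact neighbourhood of $\supp\xi$, and let $\A_F$ be the space of elements of $\A$ supported in $F$. By (\ref{local}), its topology is given by the norms
\[
[f]_m^2=\sum_{|\alpha|\leq m}\int|\p^\alpha f|^2\,d\lambda .
\]
We use the same norms for vectors with entries in $\A$.

Put $\eta=(1-|\xi|^2)^{1/2}\in\A$. The vectors $\xi\oplus\eta$ and $0\oplus1$ of $\A^{n+1}$ have length one at every point, and their inner product $\eta$ is positive. They are therefore exchanged by the self-adjoint unitary $R\in M_{n+1}(\A)$ which is $1$ on the line spanned by their sum and $-1$ on its orthogonal complement. For $f\in\A_F$ put
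\[
v(t)=R\big(e^{it\D}(f\xi)\oplus f\eta\big),\qquad\text{so that }v(0)=0\oplus f .
\]
By Lemma \ref{prop} there is $\eps>0$, independent of $f$, such that $v(t)$ is supported in $W$ for $|t|\leq\eps$. By (\ref{local}),
\[
v'=\sum_{j=1}^dH_j\p_jv+H_0v,\qquad H_0,\dots,H_d\in M_{n+1}(\A),
\]
where $H_j=R(ic_j\oplus0)R$ is Hermitian for $j\geq1$. For such $j$ and any $w\in\A^{n+1}$ we have $2\re(w,H_j\p_jw)=\p_j(w,H_jw)-(w,(\p_jH_j)w)$. By (\ref{div}), the integral of this function is bounded by $C[w]_0^2$. Since the $\p_j$ commute on $W$, the commutator $[\p^\alpha,H_j\p_j]$ involves at most $|\alpha|$ derivatives. Taking $w=\p^\alpha v$ and using Gronwall's lemma, we obtain
\[
[v(t)]_m\leq e^{C_m|t|}[f]_m\qquad\text{for }|t|\leq\eps .
\]

The last component of $v(t)$ is $f+\big(\xi,(e^{it\D}-1)f\xi\big)$, which lies in $\A_F$. Its derivative at $t=0$ is $Y_\xi f+qf$, where $q=i(\xi,\D\xi)$. Let $S_tf$ be this component multiplied by $1-tq$. After increasing $C_m$ we have
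\[
[S_tf]_m\leq e^{C_m|t|}[f]_m,\qquad S_tf=f+tY_\xi f+O(t^2),
\]
the second uniformly for $f$ in bounded subsets of $\A_F$. Consider the polygonal curves which take the values $(S_{\pm1/M})^kf$ at the times $\pm k/M$, $k\geq0$. On compact time intervals they are bounded and Lipschitz in each norm, uniformly in $M$. A subsequence converges as $M\to\infty$, and the limit satisfies $f(t)=f+\int_0^tY_\xi f(\tau)\,d\tau$.

An arbitrary $f\in\A$ is the sum of an element of $\A_F$ and an element which vanishes near $\supp\xi$. The latter is killed by $Y_\xi$. So the equation $f'(t)=Y_\xi f(t)$ has a solution for every initial value in $\A$. By (\ref{div}), every solution satisfies $\|f(t)\|_{L^2}\leq e^{C|t|}\|f(0)\|_{L^2}$. Hence solutions are unique, and $\alpha_t:f(0)\mapsto f(t)$ is continuous by the closed graph theorem. Products, adjoints, time translates and derivatives of solutions are solutions. So the $\alpha_t$ form a group of $*$-automorphisms commuting with $Y_\xi$.

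The spectrum of $f$ in $\A$ is its range, so $\alpha_t$ preserves the supremum norm. Thus $\alpha_tf=f\circ\varphi_t$ for homeomorphisms $\varphi_t$ of $X$. They fix the points outside $\supp\xi$, where $Y_\xi$ vanishes.
\end{proof}

\subsubsection{$X_0$ is a smooth manifold}

We construct a leaf through $x$ as in Sussmann's orbit theorem \cite{Su}. Let $G$ be the group generated by all the automorphisms of Lemma \ref{flow}. It preserves $W$. By the Banach--Steinhaus theorem, each group $\alpha_t$ is equicontinuous on bounded time intervals. So a product of such groups, applied to $f\in\A$, is a smooth function of the parameters and may be differentiated by the product rule.

Conjugation by $G$ preserves tangent derivations. To prove this, let $\alpha_t$ be generated by $Y=Y_\xi$, and suppose that all the $\p_jf$ vanish at $y\in W$. The functions $w_j(t)=(\alpha_t\p_j\alpha_{-t}f)(y)=(\p_j\alpha_{-t}f)(\varphi_ty)$ satisfy
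\[
w_j'(t)=\big([Y,\p_j]\alpha_{-t}f\big)(\varphi_ty)=\sum_k\big([Y,\p_j]a_k\big)(\varphi_ty)\,w_k(t),\qquad w_j(0)=0 .
\]
So they vanish identically. For tangent $Z$ it follows that $(\alpha_tZ\alpha_{-t}f)(y)=(Z\alpha_{-t}f)(\varphi_ty)=0$, as required.

Consider the derivations $\gamma Y_\xi\gamma^{-1}$ with $\gamma\in G$ and $\xi$ as in Lemma \ref{flow}. Their values at $x$ span a subspace of the finite dimensional space $T_x$. By differentiating in the parameters of $\gamma$, we see that this subspace contains the values of all iterated brackets of these $Y_\xi$. Every element of $\Hi$ agrees near $x$ with a constant multiple of such a $\xi$, so the subspace is all of $T_x$.

Choose $Z_1,\dots,Z_d$ among the $\gamma Y_\xi\gamma^{-1}$ giving a basis of $T_x$. They generate one-parameter subgroups $\alpha^1,\dots,\alpha^d$ of $G$. Define a continuous map $\Psi:\R^d\to W$ by
\[
f(\Psi(t))=(\alpha^1_{t_1}\cdots\alpha^d_{t_d}f)(x).
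\]
With $\gamma=\alpha^{i+1}_{t_{i+1}}\cdots\alpha^d_{t_d}$, we have $\p(f\circ\Psi)/\p t_i=(\gamma^{-1}Z_i\gamma f)(\Psi(t))$. Since $\gamma^{-1}Z_i\gamma$ is tangent,
\[
d(f\circ\Psi)=\sum_j\big((\p_jf)\circ\Psi\big)\,d(a_j\circ\Psi).
\]
The smooth map $a\circ\Psi$ has invertible derivative $(Z_ia_j(x))$ at $0$. So $\psi=\Psi\circ(a\circ\Psi)^{-1}$ is defined on a ball about $0$ and satisfies the hypotheses of Lemma \ref{open}. Hence $x$ is a smooth point, and 1) is proved.

\subsubsection{The orientation}

Let $c=\sum a_0\otimes\cdots\otimes a_p$ be a Hochschild cycle. For derivations $Z_1,\dots,Z_p$ of $\A$ put
\[
\Omega(Z_1,\dots,Z_p)=\sum a_0\,(Z_1a_1)\cdots(Z_pa_p).
\]
This is alternating, by the graded commutativity of the cup product \cite{Ge}. Explicitly, apply the linear map
\[
f_0\otimes\cdots\otimes f_{p-1}\longmapsto f_0\,(Z_1f_1)\cdots(Z_jZ_{j+1}f_j)\cdots(Z_pf_{p-1})
\]
to the equation $bc=0$, where $b$ is the Hochschild boundary. All terms cancel by the Leibniz rule, except the two cross terms in $Z_jZ_{j+1}(a_ja_{j+1})$. What remains is
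\[
\Omega(\dots,Z_j,Z_{j+1},\dots)+\Omega(\dots,Z_{j+1},Z_j,\dots)=0 .
\]

Each matrix entry of $\pi(c)$ is a sum of values of $\Omega$ on entries of $[\D,\cdot\,]$. This has two consequences. First, $\pi(c)$ does not change if $c$ is antisymmetrised in $a_1,\dots,a_p$. Second, if $\pi(c)(x)\neq0$, then $T_x$ carries a nonzero alternating $p$-form, and so $\dim T_x\geq p$.

Under the hypotheses of 2) we conclude that $\dim T_x=p$ everywhere, so the geometry is classical by 1). Take real local coordinates $y_j$, and write $\sum a_0\,da_1\wedge\cdots\wedge da_p=h\,dy_1\wedge\cdots\wedge dy_p$. Then $\pi(c)=h\Sigma$, where $\Sigma$ is the antisymmetrised product of the skew-Hermitian matrices $[\D,y_j]$. We have $\Sigma^*=(-1)^{p(p+1)/2}\Sigma$. Since $\pi(c)$ is self-adjoint and invertible, $h$ does not vanish and $\bar h=(-1)^{p(p+1)/2}h$. So a constant multiple of $\sum a_0\,da_1\wedge\cdots\wedge da_p$ is a real volume form. This proves 2).

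\subsection{Proof of 3)}

Assume that the geometry is regular, and fix any $x\in X$. In \ref{s1} and \ref{s2} we choose functions $a_1,\dots,a_d$, operators $A_j$ which translate them, and an operator $V$ which commutes with them. In \ref{s3} we prove an elliptic estimate for $V$ on distributions carried by the fibre $\{a=0\}$. In \ref{s4} we deduce that near $x$ the measure $\lambda_0$ is concentrated at $x$. In \ref{s5} we move this conclusion to the other fibres and obtain a chart.

\subsubsection{The algebra of symbols}\label{s1}

Let $\B$ be the algebra of regular operators in $\End_\A\Hi$. It contains $\A$ and $[\D,\A]$. Let $\TT$ be the linear span of $\B$ and the operators $T\D T'$ with $T,T'\in\B$. Every $A\in\TT$ is differential and has order $1$. Also $[A,f]\in\B$ for $f\in\A$, and by (\ref{calc}) the commutator $[\Lambda^m,A]$ has order $m$.

Write $\{\cdot,\cdot\}$ for the anticommutator, and for real $a,b\in\A$ put
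\[
g(a,b)=-\tfrac12\{[\D,a],[\D,b]\}.
\]
Part (a) below is due in substance to Connes \cite{C13}, and (c) is a form of Nelson's commutator theorem \cite{Ne}.

\begin{lemma}\label{reg}
\emph{(a)} The self-adjoint operators $g(a,b)$ are central in $\B$.

\emph{(b)} If $A\in\TT$ commutes with $\A$, then $A$ has order $0$.

\emph{(c)} If $A\in\TT$ is symmetric, the equation $u'=iAu$ has a unique solution $e^{itA}u$ in $\Hi$ for each initial value $u\in\Hi$. The $e^{itA}$ form a unitary group, and $\|e^{itA}u\|_s\leq e^{C_s|t|}\|u\|_s$ for all $s\in\Z$.
\end{lemma}

\begin{proof}
(a) Let $T\in\B$ and $u\in\Hi$. From $e^{-i\kappa a}\D e^{i\kappa a}=\D+i\kappa[\D,a]$ we get, as $\kappa\to\infty$,
\[
\|e^{i\kappa a}u\|_1=O(\kappa),\qquad e^{-i\kappa a}[\D^2,T]e^{i\kappa a}u=\kappa^2[g(a,a),T]u+O(\kappa).
\]
Since $[\D^2,T]=\{|\D|,\delta(T)\}$ has order $1$, it follows that $[g(a,a),T]=0$. Now polarise.

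(b) The operator $A$ lies in $eM_n(\A)e$, so it is bounded on $\HH$. Hence so is $\Lambda^mA\Lambda^{-m}=A+[\Lambda^m,A]\Lambda^{-m}$.

(c) Solve the finite dimensional equation $u_r'=i\Pi_rA\Pi_ru_r$ with $u_r(0)=\Pi_ru$. The derivative of $\|u_r\|_s^2$ is $2\re\langle\Lambda^su_r,i[\Lambda^s,A]u_r\rangle$, so $u_r$ satisfies the stated bounds. By the Arzel\`a--Ascoli theorem a subsequence converges to a solution. Every solution has constant norm in $\HH$, which gives uniqueness and unitarity.
\end{proof}

\subsubsection{Horizontal and vertical operators}\label{s2}

The commuting Hermitian matrices $g(a,b)(x)$ decompose $E_x$ into joint eigenspaces, each invariant under all the $[\D,f](x)$. Fix one of them, $S$. On it $g(a,b)(x)$ is a scalar $g_S(a,b)$. The form $g_S$ is positive semidefinite. It depends only on the functionals which $a$ and $b$ define on $T_x$, so it has finite rank $d\leq\dim T_x$.

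Choose real $a_1,\dots,a_d\in\A$ vanishing at $x$ with $g_S(a_j,a_k)=\delta_{jk}$, and put $c_j=[\D,a_j]$. The $a_j$ belong to a $d$-patch $(W,a,\p)$ around $x$, so we have the measures $\lambda_t$ of Lemma \ref{slice}. For real $f$, the element $f-\sum_jg_S(a_j,f)a_j$ is null for $g_S$. Therefore
\begin{equation}\label{null}
[\D,f](x)=\sum_jg_S(a_j,f)\,c_j(x)\quad\text{on }S .
\end{equation}

Some real polynomial in the $g(a,b)$ is equal at $x$ to the projection onto $S$. Apply to it a real smooth function which is $0$ near $0$ and $1$ near $1$. After shrinking $W$, we obtain a central self-adjoint $P\in\B$ such that $P(x)$ is the projection onto $S$, and $P(y)$ is a projection of rank $\dim S$ for every $y\in W$. We may also assume that the central element $\det(g(a_j,a_k))$ of $\B$ is at least $1/2$ on the range of $P(y)$ for $y\in W$.

Let $\chi$ be a cutoff supported in $W$ and equal to $1$ on an open neighbourhood $W_1$ of $x$. Put $Q=\chi P$, so that $PQ=Q$. By Cramer's rule and functional calculus there are central self-adjoint $g^{jk}\in\B$ with $\sum_kg^{jk}g(a_k,a_l)Q=\delta_{jl}Q$. Define
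\[
L_k=[\D^2,a_k]=\{\D,c_k\},\qquad
A_j=\frac i4\sum_kQ\{g^{jk},L_k\}Q,\qquad
V=Q\D Q-\frac i2\sum_j\{c_j,A_j\}.
\]
These operators lie in $\TT$. The $L_k$ are skew-symmetric, and $A_j$ and $V$ are symmetric. For real $f$ we have $[L_k,f]=-2g(a_k,f)$, and so
\begin{equation}\label{symb}
[A_j,f]=-iQ^2\sum_kg^{jk}g(a_k,f),\qquad
[V,f]=Q^2\Big([\D,f]-\sum_{j,k}c_jg^{jk}g(a_k,f)\Big).
\end{equation}
Together with (\ref{null}), this gives
\begin{equation}\label{comm}
[A_j,a_l]=-i\delta_{jl}Q^2,\qquad[V,a_l]=0,\qquad[V,f](x)=0\ \text{ for all }f\in\A .
\end{equation}
Put $B_k=-\frac12Q^2\sum_jc_jg^{jk}\in\B$. By (\ref{symb}) and Lemma \ref{reg}(b),
\begin{equation}\label{split}
\D Q^2-V-\sum_kB_kL_k\quad\text{has order }0 .
\end{equation}

\subsubsection{$V$ is elliptic along the fibre}\label{s3}

For a positive integer $s$ let $\NN_s=\{w\in\HH_{-s}:a_1w=\cdots=a_dw=0\}$. The point of the next lemma is that, for large $s$, the terms $B_kL_k$ in (\ref{split}) account for only a small fraction of the norm of an element of $\NN_s$.

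\begin{lemma}\label{ell}
If $s$ is large enough, then for all $w\in\NN_s$ with $Qw=w$,
\[
\|w\|_{-s}\leq C_s\big(\|Vw\|_{-s-1}+\|w\|_{-s-1}\big).
\]
\end{lemma}

\begin{proof}
Constants without a subscript are independent of $s$. Put $z=\Lambda^{-s}w\in\HH$ and fix $k$. Since $a_kw=0$, we have $a_kz=-[\Lambda^{-s},a_k]\Lambda^sz$. By (\ref{calc}), the operator on the right is $s\,\delta(a_k)\Lambda^{-1}$ up to order $-2$. Since $L_k=\{|\D|,\delta(a_k)\}$, the operator $\Lambda^{-2}L_k$ is $2\delta(a_k)\Lambda^{-1}$ up to order $-2$. Hence
\begin{equation}\label{vir1}
a_kz=\frac s2\,\Lambda^{-2}L_kz+R_sz,
\end{equation}
where $R_s$ has order $-2$. In particular $a_kz\in\HH_1$.

We claim that
\begin{equation}\label{vir2}
\re\langle a_kz,L_kz\rangle=\langle z,g(a_k,a_k)z\rangle .
\end{equation}
For vectors in $\HH_1$ this follows from the skew-symmetry of $L_k$ and the relation $[a_k,L_k]=2g(a_k,a_k)$. Apply it to $J_\eps z$, where $J_\eps=(1+\eps\Lambda)^{-1}$. The operators $\Lambda[a_k,J_\eps]=(1-J_\eps)\delta(a_k)J_\eps$ tend strongly to $0$ with $\eps$. So $a_kJ_\eps z\to a_kz$ in $\HH_1$, while $L_kJ_\eps z\to L_kz$ in $\HH_{-1}$. This proves the claim.

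Substituting (\ref{vir1}) in (\ref{vir2}) gives $\frac s2\|L_kz\|_{-1}^2\leq C\|z\|^2+C_s\|z\|_{-1}\|L_kz\|_{-1}$. Therefore
\[
\|L_kz\|_{-1}\leq Cs^{-1/2}\|z\|+C_s\|z\|_{-1}.
\]
Now apply (\ref{split}) to $w$ and commute $\Lambda^{-s}$ past $B_kL_k$. We obtain
\[
\D z=\Lambda^{-s}Vw+\sum_kB_kL_kz+R_s'z,
\]
where $R_s'$ has order $0$. The norm of $B_k$ on $\HH_{-1}$ does not depend on $s$, so
\[
\|z\|\leq\|\D z\|_{-1}+\|z\|_{-1}\leq\|Vw\|_{-s-1}+Cs^{-1/2}\|z\|+C_s\|z\|_{-1}.
\]
For large $s$ the middle term is absorbed by the left side.
\end{proof}

\subsubsection{The point $x$ is isolated in its fibre}\label{s4}

Fix $s\geq s_0$ for which Lemma \ref{ell} holds. The elements of $\HH_s$ are then continuous sections of $E$. The last step of the next proof is Lax's argument for symmetrisable operators \cite{La}.

\begin{lemma}\label{isol}
There is an open neighbourhood $W_2\subset W_1$ of $x$ with $W_2\cap\supp\lambda_0\subset\{x\}$.
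\end{lemma}

\begin{proof}
Let $\chi_1$ be a cutoff supported in $W_1$ with $\chi_1(x)=1$. Put $Q_1=\chi_1P$, so that $QQ_1=Q_1$. For an even function $0\leq\beta\in C_c^\infty(\R)$ of integral $1$, put
\[
K=Q_1\Big(\int\beta(\tau)e^{i\tau V}d\tau\Big)Q_1 .
\]
This operator is symmetric, has order $0$, and commutes with $h(a)$ for all smooth $h$. The operator $[V,Q_1]$ commutes with $\A$, because $Q_1$ is central in $\B$. So it has order $0$ by Lemma \ref{reg}(b). An integration by parts in $\tau$ now shows that $VK$ has order $0$. For $w\in\NN_s$ we may apply Lemma \ref{ell} to $Kw$, and we get $\|Kw\|_{-s}\leq C\|w\|_{-s-1}$. Thus $K$ is compact on $\NN_s$.

By (\ref{leib}) and (\ref{comm}), there is $M\in\End E_x$ with $(Vu)(x)=Mu(x)$ for all $u\in\Hi$. Hence
\[
(Ku)(x)=M_1u(x),\qquad M_1=P(x)\Big(\int\beta(\tau)e^{i\tau M}d\tau\Big)P(x).
\]
Take $\beta$ with small support, so that $M_1$ is close to $P(x)$. Then $M_1^*$ has an eigenvector $v\neq0$ with eigenvalue $\kappa\neq0$. Define $w_0\in\HH_{-s}$ by $\langle w_0,u\rangle=(v,u(x))$. It satisfies $Kw_0=\kappa w_0$.

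Let $\nu=\chi\lambda_0$, a finite measure which agrees with $\lambda_0$ on $W_1$. If $x\notin\supp\nu$ there is nothing to prove, so suppose that $x\in\supp\nu$. For $u,u'\in\Hi$, the functions $(Ku,u')$ and $(u,Ku')$ are supported in $W_1$, and they have the same integral against $h(a)\lambda$ for every $h$. So $I_{(Ku,u')}=I_{(u,Ku')}$. Evaluating at $t=0$ gives
\begin{equation}\label{sym}
\int(Ku,u')\,d\nu=\int(u,Ku')\,d\nu ,
\end{equation}
and this extends by continuity to $u,u'\in\HH_s$. In other words, the map $\iota:\HH_s\to\HH_{-s}$ given by $\iota u=u\nu$ commutes with $K$.

The kernel $\II$ of $\iota$ consists of the sections which vanish on $\supp\nu$. It is invariant under $K$ and contains each $a_j\HH_s$. Its annihilator $\II^\perp\subset\HH_{-s}$ is therefore a closed $K$-invariant subspace of $\NN_s$. This subspace contains $w_0$ and the range of $\iota$.

The compact operator $K$ on $\II^\perp$ is the adjoint of $K$ on $\HH_s/\II$. By the Riesz--Schauder theorem, the $\bar\kappa$-eigenspace in $\HH_s/\II$ and the $\kappa$-eigenspace in $\II^\perp$ have the same finite, nonzero dimension. By (\ref{sym}), $\kappa$ is real. So $\iota$ maps the first eigenspace injectively into the second, and hence onto it.

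Thus $w_0=u\nu$ for a continuous section $u$. This section vanishes on $\supp\nu\setminus\{x\}$, while $\nu(\{x\})u(x)=v\neq0$. So $x$ is isolated in $\supp\nu$.
\end{proof}

\subsubsection{$X$ is a smooth manifold}\label{s5}

For $t\in\R^d$ put $A^t=\sum_jt_jA_j$. By Lemma \ref{prop} there are $\eps>0$ and an open neighbourhood $W_3\subset W_2$ of $x$ with the following property. If $u\in\Hi$ is supported in $W_3$ and $|t|<\eps$, then $u_\tau=e^{i\tau A^t}u$ is supported in $W_2$ for $0\leq\tau\leq1$. Shrink $W_3$ so that $|a|<\eps$ on it.

Suppose also that $Pu=u$. Since $(1-P)A^t=0$, we have $Pu_\tau=u_\tau$, and so $Qu_\tau=u_\tau$. By (\ref{comm}) and the chain rule, $h(a+\tau t)u_\tau$ solves the same equation as $u_\tau$ for every smooth $h$. Its norm is therefore constant, and $\|h(a)u\|=\|h(a+t)u_1\|$. As $h$ is arbitrary, $I_{|u|^2}(t)=I_{|u_1|^2}(0)$. By Lemma \ref{isol} this reads
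\begin{equation}\label{trans}
\int|u|^2\,d\lambda_t=\lambda_0(\{x\})\,|u_1(x)|^2,\qquad\text{where }u_1(x)\in S .
\end{equation}
Taking $u\neq0$ and integrating over $t$, we see that $\lambda_0(\{x\})>0$.

Suppose that $W_3\cap\supp\lambda_t$ contains two points $y\neq y'$. As $u$ ranges over the sections considered above, the pairs of values $u(y),u(y')$ fill a space of dimension $2\dim S$. So there is such a $u$ with $u_1(x)=0$ which does not vanish at both points. This contradicts (\ref{trans}). Hence $W_3\cap\supp\lambda_t$ contains at most one point, which we call $y_t$ when it exists. Note that $a(y_t)=t$.

Take a cutoff $b$ supported in $W_3$ with $b(x)=1$. The set $U=\{I_b>0\}$ is an open neighbourhood of $0$ in $\R^d$. For $t\in U$ the point $y_t$ exists, and
\[
f(y_t)=I_{bf}(t)/I_b(t)\qquad\text{for all }f\in\A .
\]
In particular $t\mapsto y_t$ is continuous on $U$. The element $I_b(a)f-I_{bf}(a)$ of $\A$ vanishes on $W_3\cap\supp\lambda_t$ for every $t$. So it vanishes $\lambda$-almost everywhere on $W_3$, and hence everywhere on $W_3$. Thus every $f\in\A$ is a smooth function of $a$ on $W_4=W_3\cap a^{-1}(U)$. Since $\A$ separates points, $a$ is injective on $W_4$, and it is a homeomorphism onto $U$ with inverse $t\mapsto y_t$.

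So $x$ is a smooth point and $\dim T_x=d$. As $x$ was arbitrary, the geometry is classical. As $S$ was arbitrary, each form $g_S$ has rank $\dim T_x$, and so is a Euclidean metric on $T_x^*X$. On $S$ we have $[\D,f](x)^2=-g_S(df,df)$ for real $f$. Hence $S$ is a Clifford module and $\D$ is elliptic. This proves 3).

\subsection{Completion of the Proof}

\subsubsection{Proof of 4)}

Suppose first that the geometry is regular. By 3) it is classical and $\D$ is elliptic. By 1), each component of $X$ has dimension at most $p$. A component of smaller dimension would have $\lambda$-measure zero, by (\ref{weyl}) and Lemma \ref{dix}. This is impossible, so $X$ has dimension $p$.

In the orientable case, the geometry is classical and $X$ has dimension $p$ by 2).

Suppose that $p=1$, so that $\dim T_x\leq1$. If $T_x=0$, then Lemma \ref{open} with $d=0$ shows that $x$ is isolated. Its indicator function then acts as an operator of finite rank, and so $\lambda(\{x\})=0$. This contradicts Lemma \ref{basic}(a). Hence $\dim T_x=1$ everywhere, and the geometry is classical by 1).

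It remains to prove ellipticity in the last two cases. Work in a chart in which $\lambda=\rho\,dy$. Use an orthonormal frame and the factor $\rho^{1/2}$ to identify the sections supported there, isometrically, with vector valued functions on $\R^p$. Let $\chi$ be a real test function in the chart, and let
\[
G_{y,\zeta}(t)=(r/\pi)^{p/4}\exp\big(ir\zeta\cdot t-r|t-y|^2/2\big).
\]
These coherent states resolve the identity. So if $(v_i)$ is an orthonormal basis of eigenvectors of $\sigma(y,\zeta)$,
\[
r^{-p}\Tr(\chi^2\Pi_r)=(2\pi)^{-p}\iint\sum_i\|\Pi_r\,\chi G_{y,\zeta}v_i\|^2\,dy\,d\zeta .
\]
If $v_i$ has eigenvalue $\mu$, then $\|(\D/r-\mu)\chi G_{y,\zeta}v_i\|\to0$ as $r\to\infty$. When $|\mu|<1$, the corresponding term therefore tends to $\chi(y)^2$. Fatou's lemma and Lemma \ref{dix} give $\int\chi^2\Theta\,dy\leq\int\chi^2\rho\,dy$, with $\Theta$ as in (\ref{Theta}). The function $\Theta$ is lower semicontinuous and $\rho$ is continuous, so $\Theta\leq\rho$ at every point.

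If $\sigma(y,\zeta_0)$ were singular for some $\zeta_0\neq0$, then $\sigma(y,\zeta)$ would have an eigenvalue in $(-1,1)$ for all $\zeta$ in a tube of fixed radius about $\R\zeta_0$. This would give $\Theta(y)=\infty$. So $\D$ is elliptic.

\subsubsection{$X$ is spin$^c$ or spin}

Assume the hypotheses of 5). By 3) and 4), $X$ has dimension $p$ and each summand $S$ of $E_x$ has dimension at least $2^{[p/2]}$. So $S=E_x$. Thus $g$ is a Riemannian metric and $E$ is a bundle of irreducible Clifford modules.

The operator $\Gamma$ preserves $\Hi$ and commutes with $\A$, so it is a bundle map. By Schur's lemma, the Clifford product of an orthonormal coframe, multiplied by $i^{[(p+1)/2]}$, equals $\pm\Gamma$. The coframes giving the positive sign orient $X$. By Section \ref{geom}, $E$ is the spinor bundle of a spin$^c$ structure. By (\ref{weyl}) and Lemma \ref{dix}, $\lambda$ is a constant multiple of the Riemannian measure. So $\D$ and a Dirac operator on $E$ are symmetric for the same inner product and have the same principal symbol. They therefore differ by a self-adjoint endomorphism.

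Write the volume form as a finite sum $\sum a_0\,da_1\wedge\cdots\wedge da_p$. The antisymmetrisation of $\sum a_0\otimes\cdots\otimes a_p$ in $a_1,\dots,a_p$ is a Hochschild cycle, and a constant multiple of it is represented by $\Gamma$. Finally, a real structure $J$ preserves $\Hi$ and is $\A$-antilinear, so it is a charge conjugation on $E$. This completes the proof of Theorem \ref{main}. \hfill$\Box$

\section{A Geometry which is not a Manifold}

The hypotheses of 4) cannot be removed in any integer dimension greater than one.

\begin{theorem}\label{counter}
For each integer $p\geq2$ there is a weak geometry, absolutely continuous in dimension $p$ for every Dixmier trace, whose spectrum is not a topological manifold.
\end{theorem}

We begin with $p=2$. Let $(y,\theta)$ be the coordinates on $T^2=(\R/2\pi\Z)^2$. Let $\A$ consist of the smooth functions $f$ for which $\p_\theta f$ vanishes to infinite order on the circle $y=0$. Its spectrum $X$ is the torus with this circle pinched to a point. Put
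\[
m(y)=\sin^{-2}(y/2),\qquad\HH=L^2(T^2,\C^2),\qquad
\D=-i\begin{pmatrix}m^3\p_\theta&\p_y\\ \p_y&-m\,\p_\theta\end{pmatrix}.
\]
Note that $m\geq1$ and $|m'|\leq m^{3/2}$. The large coefficients force the nonconstant modes in $\theta$ to vanish at the pinch. The unequal powers of $m$ keep the density $\Theta$ bounded away from zero there.

To define the domain, decompose into Fourier modes $e^{ik\theta}$ and put $\D=\bigoplus_k\D_k$, where
\[
\D_k=\begin{pmatrix}km^3&-i\p_y\\-i\p_y&-km\end{pmatrix}.
\]
The operator $\D_0$ has its usual domain on the circle. For $k\neq0$, the operator $\D_k$ has its maximal domain on $(0,2\pi)$. Clearly $\D$ preserves $\A^2$ and satisfies the first order condition there.

\begin{lemma}
The operator $\D$ is self-adjoint and $\Hi=\A^2$.
\end{lemma}

\begin{proof}
Let $k\neq0$. If $u\in\Dom\D_k$ has compact support in $(0,2\pi)$ and components $u_1,u_2$, then
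\begin{equation}\label{coer}
\re\big\langle\mathrm{diag}(1,-1)u,\D_ku\big\rangle=k\int\big(m^3|u_1|^2+m|u_2|^2\big)\,dy .
\end{equation}
Fix $\beta\in C_c^\infty(\R)$ with $0\leq\beta\leq1$ and $\beta=1$ on $[0,1]$. For a general $u\in\Dom\D_k$ and real $j$, apply (\ref{coer}) to $\varrho u$, where $\varrho=m^{j-1/2}\beta(m/R)$. We have $|\varrho'|\leq C_jm^j$, uniformly in $R$. Using the Cauchy--Schwarz inequality and letting $R\to\infty$, we get
\[
|k|\,\|m^ju\|\leq\|m^{j-1}\D_ku\|+C_j\|m^{j-1/2}u\| .
\]
Combining this with the same inequality for $j-1/2$ gives $|k|\,\|m^ju\|\leq C_j(\|m^{j-1}\D_ku\|+\|m^{j-1}u\|)$. By induction, for integers $j\geq0$ and $u\in\Dom\D_k^j$,
\begin{equation}\label{weight}
\|(km)^ju\|\leq C_j\sum_{l\leq j}\|\D_k^lu\|,
\end{equation}
with $C_j$ independent of $k$. In particular $mu\in L^2$ for $u\in\Dom\D_k$, and so $\beta(m/R)u\to u$ in the graph norm. The maximal and minimal domains of $\D_k$ therefore agree, and $\D$ is self-adjoint.

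Let $u\in\Hi$. Its zero mode is smooth on the circle, so we may assume that this mode vanishes. By (\ref{weight}), all the functions $m^j\p_\theta^l\D^iu$ are in $L^2$. The formula for $\D$ expresses $\p_yu$ in terms of $\D u$ and $\p_\theta u$, and every derivative of $m$ is bounded by a power of $m$. By induction on $i$, all the functions $m^j\p_\theta^l\p_y^iu$ are in $L^2$ on the cylinder $y\neq0$. By the Sobolev embedding theorem, $u$ is smooth and vanishes to infinite order at $y=0$.
\end{proof}

\begin{lemma}\label{diag}
For $r\geq1$ and continuous $f\geq0$ we have $\Tr(f\Pi_r)\leq Cr^2\int f\,dy\,d\theta$.
\end{lemma}

\begin{proof}
The mode $k=0$ contributes at most $Cr\int f$. Let $k\neq0$, and let $u$ be a unit vector in the spectral subspace of $\D_k$ for $[-r,r]$. By (\ref{coer}) and Fatou's lemma, $|k|\int(m^3|u_1|^2+m|u_2|^2)\leq r$. We also have
\[
|u_2'|\leq|(\D_ku)_1|+|k|m^3|u_1|,\qquad|u_1'|\leq|(\D_ku)_2|+|k|m|u_2| .
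\]
It follows that
\begin{equation}\label{grad}
\int\frac{|u'|^2}{r+|k|m^3}\,dy\leq4r .
\end{equation}
Fix $y\in(0,2\pi)$, and put
\[
q=1+|k|m(y)/r,\qquad\ell=\big(r^2+r|k|m(y)^3\big)^{-1/2}.
\]
Then $\ell^{-1}\leq rm(y)q^{1/2}$. Also $\ell\leq|\sin(y/2)|^3$, so $m$ is comparable to $m(y)$ on the interval $I$ of length $\ell$ centred at $y$. By (\ref{grad}), $\|u'\|_{L^2(I)}\leq C\ell^{-1}$. By (\ref{weight}) with $j=0$ and $j=2$, we have $\|u\|_{L^2(I)}\leq Cq^{-2}$. Hence
\[
|u(y)|^2\leq\ell^{-1}\|u\|_{L^2(I)}^2+2\|u\|_{L^2(I)}\|u'\|_{L^2(I)}\leq C\,r\,m(y)\,q^{-3/2}.
\]
By Bessel's inequality, a bound of the same form holds for the sum of $|u(y)|^2$ over an orthonormal basis of the spectral subspace. Finally,
\[
\sum_{k\geq1}rm\,(1+km/r)^{-3/2}\leq\int_0^\infty rm\,(1+km/r)^{-3/2}\,dk=2r^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For general $p$ we take the product with a flat torus $T^{p-2}$. The algebra is defined by the same condition on $T^p$, and the operator is $\D\otimes\gamma_0-i\sum_{j=1}^{p-2}\gamma_j\p_j$. Here $\gamma_0,\dots,\gamma_{p-2}$ are anticommuting Hermitian matrices with square $1$. The square of this operator is $\D^2$ plus the Laplacian of $T^{p-2}$. So its smooth domain is again a free module, and we have a weak geometry with respect to Lebesgue measure. We keep the notation $(\A,\HH,\D)$ for the product. Lemma \ref{diag} gives
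\begin{equation}\label{unif}
\Tr(f\Pi_r)\leq Cr^p\int_{T^p}f\qquad\text{for }f\geq0,\ r\geq1 .
\end{equation}
In particular $N(r)=O(r^p)$.

We claim that $r^{-p}\Tr(f\Pi_r)\to\int f\Theta$ for every continuous $f$. First let $f\geq0$ be smooth and supported in $y\neq0$. Replace $m$ by a smooth positive function on the circle which agrees with it near $\supp f$. This gives an elliptic operator $\tilde\D$ on $T^p$. By Lemma \ref{prop}, $e^{it\D}f=e^{it\tilde\D}f$ for small $t$. So (\ref{weyl}) holds for $\D$ whenever $\phi$ is an even Schwartz function with compactly supported Fourier transform. By (\ref{unif}) and density it holds for all even Schwartz functions. Approximation from above and below then gives it for the indicator function of $[-1,1]$. By (\ref{unif}), the claim extends to all continuous $f$.

We compute $\Theta$ for $p=2$. If $\zeta$ and $k$ are dual to $y$ and $\theta$, then
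\[
\tr\sigma^{-2}=\frac{2\zeta^2+(m^6+m^2)k^2}{(\zeta^2+m^4k^2)^2}.
\]
Using polar coordinates for the pair $(\zeta,m^2k)$, we find
\[
(2\pi)^2\Theta=\frac1{2m^2}\int_0^{2\pi}\big(2\cos^2\varphi+(m^2+m^{-2})\sin^2\varphi\big)\,d\varphi=\frac\pi2\big(1+\sin^4(y/2)\big)^2 .
\]
By homogeneity, taking the product with $T^{p-2}$ multiplies $\Theta$ by a positive constant. So in every dimension $\Theta=h^2$ for a positive invertible $h\in\A$.

By Lemma \ref{dix}, $\Tr_\omega(f\Lambda^{-p})=\int fh^2$. Let $\lambda$ be $h^2$ times Lebesgue measure, and identify $\Hi$ with a free module by $u\mapsto u/h$. Then axioms i) and v) hold.

The spectrum is the product of the pinched torus with $T^{p-2}$. Near the pinch, the pinched torus consists of two discs joined at their centres. So the local homology of the spectrum in degree $p$ is $\Z^2$ at these points, and the spectrum is not a topological manifold.
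\end{proof}

Two simpler examples show that the axioms of a weak geometry are needed in 3). Let $\A$ be the even smooth functions on the circle, whose spectrum is a closed interval. With $\D=|{-i\p_\theta}|$ on the even part of $L^2$, the triple is finite, regular and absolutely continuous in dimension $1$, but it is not of first order. With $\D=-i\p_\theta$ on all of $L^2$, it is regular and of first order, and $\Hi=\A\oplus\A\sin\theta$ is free. What fails in this case is the condition on the inner product in axiom i). We have not determined whether $\A=C^\infty(X)$ follows without the first order axiom when regularity and orientability are both assumed.

\end{document}
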